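# The critical index for almost everywhere Bochner–Riesz summability on closed manifolds of dimension $n\ge 4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the order of Bochner–Riesz summation that guarantees almost everywhere convergence on every closed Riemannian manifold of dimension $n\ge4$. For data in $L^p$, $1\le p<2$, the critical order is $n\left(\frac1p-\frac12\right)$, and a single smooth manifold realizes it for all such $p$. In particular, the means of an integrable function can diverge on a set of positive measure at orders above Bochner's index $\frac{n-1}{2}$, although they converge in norm. Consequences for localization and for partial sums of Sobolev functions are also obtained.

## 1. Introduction

High-frequency waves travel along geodesics, and geodesics do not depend on the frequency. For this reason many questions about the summation of eigenfunction expansions reduce to the geometry of tubes. Pointwise convergence has an additional feature, since each point may select its own frequency. One must then know whether the different frequencies emitted by a single source can end up in different places.

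Let $M$ be $\mathbb R^n$ or a closed Riemannian $n$-manifold, and put $P=\sqrt{-\Delta}$. The Bochner–Riesz means of order $\delta\ge0$ and their maximal operator are
$$
B_R^\delta f=\left(1-\frac{P^2}{R^2}\right)_+^\delta f,\qquad B_*^\delta f=\sup_{R>0}|B_R^\delta f|.
$$

In $\mathbb R^n$, norm convergence is tied to the restriction and Kakeya problems. Moreira [Mor26] used two-ends incidence estimates to improve the range in all three problems in $\mathbb R^4$. The full conjectures follow from the local smoothing theorem since announced in [OAI26]. Pointwise convergence for $p<2$ is less well understood. Stein [Ste58] proved it for $\delta>(n-1)\left(\frac1p-\frac12\right)$, which at $p=1$ is Bochner's index $\frac{n-1}2$. The expected range was proposed by Tao [Tao98].

**Conjecture 1** (Maximal Bochner–Riesz conjecture). *Let $1<p<2$ and $f\in L^p(\mathbb R^n)$. Then $B_R^\delta f\to f$ almost everywhere whenever*
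$$
\delta>\max\left\{0,\ \frac{2n-1}{2p}-\frac n2\right\}.
$$

For progress in the plane we refer to Li and Wu [LW20] and to Guo and Wang [GW26].

On closed manifolds, after the work of Hörmander [Hör69], Sogge [Sog87] proved that the Euclidean condition $\delta>\frac{n-1}2$ gives convergence in the $L^1$ norm. Christ and Sogge [CS88] obtained the weak type endpoint. Minicozzi and Sogge [MS97] showed that curvature can destroy the Euclidean Kakeya-type estimates. See also the recent preprints [P1, P2].

Thus norm summability in $L^1$ does not see the geometry. Our main result is that pointwise summability does.

**Theorem 1.** *For every $n\ge4$ there is a smooth closed connected Riemannian $n$-manifold $M$ with the following property. If $1\le p<2$ and*
$$
0\le\delta<n\left(\frac1p-\frac12\right),
$$
*then some $f\in L^p(M)$ satisfies $\limsup_{R\to\infty}|B_R^\delta f|=\infty$ on a set of positive measure.*

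Above this index, convergence follows from the Hörmander multiplier theorem by a standard argument in the spirit of [Cow83, MM90], which we include in Section 3.4. The index is therefore determined.

**Corollary 1.** *Let $n\ge4$ and $1\le p<2$. The infimum of the orders $\delta$ such that $B_R^\delta f\to f$ almost everywhere, for every closed $n$-manifold and every $f\in L^p$, equals $n\left(\frac1p-\frac12\right)$.*

In dimension four the indices compare as follows.

| $p$ | Conjecture 1 in $\mathbb R^4$ | Stein's theorem in $\mathbb R^4$ | Corollary 1 |
|---|---|---|---|
| $1$ | $3/2$ | $3/2$ | $2$ |
| $4/3$ | $5/8$ | $3/4$ | $1$ |
| $7/4$ | $0$ | $3/14$ | $2/7$ |

So on closed manifolds the analogues of Conjecture 1 and of Stein's theorem both fail for every $p<2$. Theorem 1 does not decide Conjecture 1 itself, and we do not treat $n=2,3$ or the endpoint order. The proof is independent of [Mor26] and [OAI26].

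The idea is to build a spectrometer. A point source at frequency $\mu$ consists of about $\mu$ unit spectral bands, each of $L^2$ norm $\mu^{(n-1)/2}$. If these bands are sent to disjoint sets, their maximum has size $\mu^{n/2}$. We achieve this, up to $\mu^\varepsilon$, in three steps and in time $O(\log\mu)$.

1. The wave winds around the mapping torus of a hyperbolic toral automorphism. This magnifies a fixed Fourier mode of the torus into a transverse momentum of size $\mu$ which is the same for all bands. Different bands then travel in different directions.
2. A small lens converts each direction into an asymptotic position.
3. The wave unwinds through the mapping torus, which pulls these positions apart.

A fourth coordinate records the stage that the wave has reached, so that it meets the source and the lens only once.

The mapping tori are the Sol-manifolds studied in [BT00, BDV06], and the lens is obtained by Abel inversion, as in Luneburg's optics [Lun64]. To my knowledge, their use to separate frequencies is new.

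**Notation.**
- We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the frequency parameters, and $A\sim B$ if also $B\lesssim A$.
- The symbol $o(1)$ refers to the limit $\mu\to\infty$ and is uniform in the other variable parameters.
- $|E|$ is the Riemannian measure of $E$.
- For $t\ge1$ we set $\mathcal L_t=\dfrac{P^2-t^2}{2t}$ and $U_t(s)=e^{-is\mathcal L_t}$. This is a unitary group on $L^2(M)$.

## 2. Preliminaries

This section contains two standard lemmas on a closed manifold $M$, followed by the construction of the lens.

**Lemma 1** (Subordination). *For each $\delta\ge0$ there is a Schwartz seminorm $\|\cdot\|$ such that*
$$
|m(\mathcal L_t)f|\le \|m\|\,t^\delta B_*^\delta f
$$
*for all $m\in\mathcal S(\mathbb R)$, $t\ge1$ and $f\in C^\infty(M)$.*

*Proof.* Fix an integer $l\ge\delta+2$ and put $K(s)=\int_0^\infty r^{l-\delta-2}m^{(l)}(s+r)\,dr$. The beta integral and Taylor's formula give
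$$
m(u)=c_{\delta,l}\int_{\mathbb R}K(s)(s-u)_+^\delta\,ds.
$$
Up to a seminorm of $m$, we have $|K(s)|\lesssim(1+|s|)^{-\delta-2}$. For $s\ge-1$ this follows from rapid decay. For $s<-1$, split the integral smoothly near $r=|s|/2$ and integrate by parts $l$ times in the outer part.

The operator $(s-\mathcal L_t)_+^\delta$ vanishes if $s\le -t/2$. Otherwise it equals $(s+t/2)^\delta B_R^\delta$ with $R^2=t^2+2ts$. Since $s+t/2\le t(1+|s|)$, the lemma follows. ∎

**Definition 1** (Beam). Let $\pi:\Omega\to M$ be a local isometry. Let $S$ be a smooth function on $\Omega$ with $|\nabla S|=1$, and let $\Phi_s$ be its gradient flow. Suppose that the flow is defined on the support of $A_0\in C_c^\infty(\Omega)$ for $0\le s\le T$. Define $A_s$ by
$$
A_s\circ\Phi_s=(\operatorname{Jac}\Phi_s)^{-1/2}A_0 .
$$
The associated *beam* is $W(s)=\pi_*(e^{itS}A_s)$, where $\pi_*$ sums over preimages.

**Lemma 2** (Propagation). *If $\pi$ is at most $C_0$-to-one on the support of each $A_s$, then*
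$$
\|W(T)-U_t(T)W(0)\|_2\le\frac{C_0^{1/2}}{2t}\int_0^T\|\Delta A_s\|_{L^2(\Omega)}\,ds .
$$

*Proof.* The amplitude solves $\partial_sA+\nabla S\cdot\nabla A+\frac12(\Delta S)A=0$. Hence
$$
(i\partial_s-\mathcal L_t)W=\frac1{2t}\pi_*(e^{itS}\Delta A_s),
$$
and Duhamel's formula applies. ∎

The computation is local. We may therefore allow $S$ and $A_s$ to be multivalued, provided that $\nabla S$ and $e^{itS}A_s$ are single-valued.

We turn to the hyperbolic plane, with metric $G_0=dz^2+e^{-2z}dx^2$. We identify it with the upper half-plane through
$$
x+ie^z=e^{\theta+i\beta},\qquad G_0=\frac{d\theta^2+d\beta^2}{\sin^2\beta}.
$$
Consider a geodesic semicircle of radius $r$, traversed from left to right. Let $\alpha\in(0,\pi)$ be the angle between its velocity and the upward vertical. Then
$$
\sin\alpha=\frac{e^z}r,\qquad \dot z=\cos\alpha,\qquad e^{-z}\dot x=\sin\alpha=\dot\alpha. \tag{1}
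$$
We parametrize it by the arc length $\tau=\log\tan\frac\alpha2$. The ascending halves of all semicircles of radius $r$ are the gradient lines of
$$
S_r(x,z)=\frac xr+z+\int_{-\infty}^z\left(\sqrt{1-r^{-2}e^{2z'}}-1\right)dz',\qquad |\nabla S_r|=1. \tag{2}
$$
The next lemma focuses an open family of these semicircles at a single boundary point.

**Lemma 3** (The lens). *For every small $\eta>0$ there is a smooth dilation-invariant metric $G$ on $\{0<\beta<\frac\pi2\}$, equal to $G_0$ where $\sin^2\beta\le\frac12-2\eta$, with the following properties. For $r>0$ and $|\rho-\frac12|\le\eta$, let $c_{r,\rho}(\tau)$ be the $G$-geodesic which starts as the semicircle of radius $r$ and center $r/\sqrt\rho$.*

*(i) It meets $\{\sin^2\beta>\frac12-2\eta\}$ in a single arc, which lies within distance $O(\sqrt\eta)$ of $re^{i\pi/4}$. It ends at the boundary point $x_r=(1+\sqrt2)r$.*

*(ii) The normal component of $\partial_\rho c_{r,\rho}$ never vanishes.*

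*(iii) One has $\int_{c_{r,\rho}}e^{-z}dx=\pi+D(\rho)$, where $D=O(\eta)$ and $D'\ge\frac14$.*

*Proof.* Take $\psi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and set
$$
E(\rho)=\psi\!\left(\frac{\rho-1/2}\eta\right)\log\frac{1+\sqrt2}{1+\rho^{-1/2}},\qquad H(\sigma)=\frac1\pi\int_0^\sigma\frac{E'(\rho)\,d\rho}{\sqrt{\sigma-\rho}}.
$$
We have $E'=O(1)$ and $E''=O(\eta^{-1})$. Thus $H$ is smooth, vanishes for $\sigma\le\frac12-2\eta$, and satisfies $H=O(\eta^{1/2})$ and $H'=O(\eta^{-1/2})$. Abel's formula gives
$$
\int_0^\rho\frac{H(\sigma)\,d\sigma}{\sqrt{\rho-\sigma}}=E(\rho). \tag{3}
$$
Define
$$
G=\frac{d\theta^2+h(\beta)^2d\beta^2}{\sin^2\beta},\qquad h(\beta)=1+H(\sin^2\beta)\cos\beta .
$$
The function $h$ is positive for small $\eta$.

By Clairaut's relation, $\sin^2\beta$ increases along $c_{r,\rho}$ from $0$ to $\rho$ and then decreases to $0$. On both branches,
$$
\left|\frac{d\theta}{d\beta}\right|=\frac{h(\beta)\sin\beta}{\sqrt{\rho-\sin^2\beta}} . \tag{4}
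$$
The integral of (4) over the perturbed region is $O(\sqrt\eta)$, which gives the first assertion of (i). By (3), the perturbation changes the total increase of $\theta$ by $E(\rho)$. So the endpoint is $r(1+\rho^{-1/2})e^{E(\rho)}=x_r$.

For (ii), let $I(\beta,\rho)$ be the integral of the right side of (4) from $0$ to $\beta$. Then $\partial_\rho I<0$. The two branches are
$$
\theta=\log\big(r(\rho^{-1/2}-1)\big)+I(\beta,\rho)\qquad\text{and}\qquad\theta=\log x_r-I(\beta,\rho).
$$
On each of them $\partial_\rho\theta\ne0$ at fixed $\beta$, and $\partial_\theta$ is transverse to the geodesic. At the turning point the geodesic is tangent to $\partial_\theta$, while $\beta=\arcsin\sqrt\rho$ has nonzero derivative in $\rho$. This proves (ii).

Finally, $e^{-z}dx=\cot\beta\,d\theta-d\beta$. Hence (4) gives the identity in (iii), with
$$
D(\rho)=\int_0^\rho H(\sigma)\sqrt{\frac{1-\sigma}\sigma}\,\frac{d\sigma}{\sqrt{\rho-\sigma}}=O(\eta).
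$$
For $|\sigma-\frac12|\le2\eta$, the function $H(\sigma)\big(\sqrt{(1-\sigma)/\sigma}-1\big)$ has derivative $O(\eta^{1/2})$. Comparison with (3) gives $D'=E'+O(\eta)$. Since $E'(\frac12)=\frac{\sqrt2}{1+\sqrt2}>\frac12$, the bound on $D'$ follows. ∎

## 3. Proof of Theorem 1 and Sharpness

We first construct the manifold. We then prove a lower bound for the maximal operator on a set of fixed measure, and deduce divergence from it.

### 3.1. The manifold

**The mapping torus.** Let $L=\log\frac{3+\sqrt5}2>0.9$. Diagonalizing $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ gives a lattice $\Lambda\subset\mathbb R^2$ invariant under $(x,y)\mapsto(e^Lx,e^{-L}y)$. Let $\Gamma$ be the group generated by the translations in $\Lambda$ and by
$$
\gamma(x,y,z)=(e^Lx,e^{-L}y,z+L).
$$
The quotient $N=\Gamma\backslash\mathbb R^3$ is a closed manifold, and the forms $dz$, $e^{-z}dx$, $e^zdy$ descend to it. Distances in $\mathbb R^3$ refer to the metric for which these forms are orthonormal. Put $\mathbb T^2=\mathbb R^2/\Lambda$, and fix a character $e^{i(\kappa x+\kappa'y)}$ of $\mathbb T^2$ with $\kappa>0$.

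We shall use the following observation:
$$
\{|x|,|y|,|z-z_0|\le C\}\longrightarrow N\quad\text{is } O_C(1)\text{-to-one, uniformly in } z_0. \tag{5}
$$
Indeed, an element of $\Gamma$ has the form $(x,y,z)\mapsto(e^{jL}x+\lambda_1,e^{-jL}y+\lambda_2,z+jL)$. If it relates two points of this set, then $j$ and $(\lambda_1,\lambda_2)\in\Lambda$ are bounded.

**The fourth coordinate.** Choose $b\in C^\infty(\mathbb R)$ with $b=1$ on $(-\infty,-1]$, $b>0$ on $(-\infty,0)$, and $b=0$ on $[0,\infty)$. On $N\times\mathbb R_w\times\mathbb T^{n-4}_\vartheta$ consider
$$
g=G_0+e^{2z}dy^2+\big(dw-b(w)\,dz-e^{-z}dx\big)^2+|d\vartheta|^2. \tag{6}
$$
All amplitudes below are independent of $\vartheta$. The volume form is $dx\,dy\,dz\,dw\,d\vartheta$, and on functions independent of $\vartheta$,
$$
\Delta=(\partial_z+b\partial_w)^2+b'(\partial_z+b\partial_w)+(e^z\partial_x+\partial_w)^2+e^{-2z}\partial_y^2+\partial_w^2. \tag{7}
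$$
If $S(x,z)$ has unit gradient for $G_0$, then it has unit gradient for $g$. Its gradient flow moves $(x,z)$ as in the plane, fixes $y$ and $\vartheta$, and satisfies
$$
\dot w=b(w)\dot z+e^{-z}\dot x. \tag{8}
$$
These statements about $S$ remain true when $G_0$ is replaced by $G$.

**Inserting the lens.** Let $p_0\in\mathbb R^3$ be the point with $x+ie^z=e^{i\pi/4}$ and $y=0$. Fix $\eta_0<\frac1{100}$ so small that the ball $B(p_0,20\eta_0)$ embeds in $N$. Then fix $\eta\ll\eta_0^2$ as in Lemma 3.

Choose a cutoff $0\le\Xi\le1$ which is supported in $B(p_0,\eta_0)\times\{|w-\frac\pi4|<2\eta_0\}$ and equals $1$ on $B(p_0,\frac{\eta_0}2)\times\{|w-\frac\pi4|\le\eta_0\}$. In this chart, replace $g$ by $g+\Xi\,(G-G_0)$.

**Attaching the source.** Where $w\le-1$, the substitution $u=w-z$ turns (6) into $dz^2+g_z$, with
$$
g_z=e^{-2z}dx^2+e^{2z}dy^2+(du-e^{-z}dx)^2+|d\vartheta|^2. \tag{9}
$$
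Let $J=(-4.1,-3.9)$ and $\Sigma=\mathbb T^2\times J_u\times\mathbb T^{n-4}$. An $(n-2)$-torus embeds as a hypersurface in $S^{n-1}$. We may therefore regard $\Sigma$, together with a slightly longer collar, as an open subset of $S^{n-1}$.

Write points of $\mathbb R^n$ as $z\omega$, with $z\ge0$ and $\omega\in S^{n-1}$. By a partition of unity, $\mathbb R^n$ carries a metric $dz^2+g_z$ which is Euclidean for $z\le1$ and is given by (9) for $z\ge\frac32$, $\omega\in\Sigma$. Choose a smooth function $Z>\frac32$ on $S^{n-1}$ with $Z=-2-u$ on $\Sigma$.

Glue the region $\{z<Z(\omega)\}\subset\mathbb R^n$ to $N\times(-2,\infty)\times\mathbb T^{n-4}$ along the open boundary piece
$$
\{z=Z(\omega),\ \omega\in\Sigma\}=\{w=-2,\ 1.9<z<2.1\}.
$$
This piece is embedded because $L>0.2$. The two metrics are given by the same formula near it, so the result is a smooth connected open Riemannian manifold.

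Take a connected compact domain with smooth boundary whose interior contains
- the Euclidean unit ball,
- the set $N\times[-1.8,4]\times\mathbb T^{n-4}$,
- the segments $\{1\le z\le2.7\}$ over the part $|u+4|\le0.05$ of $\Sigma$.

Let $M$ be the double of this domain, with any smooth metric that agrees with ours near those three sets. We write $o$ for the center of the Euclidean ball, and put $M_1=N\times[3,4]\times\mathbb T^{n-4}$.

### 3.2. A lower bound for the maximal operator

From now on $\mu=\kappa e^{kL}$, where $k$ is a large integer.

**Proposition 1.** *There are $F\in\mathcal S(\mathbb R^n)$ and $c>0$ with the following property. Let $\chi_0$ be a smooth cutoff, supported in $B(o,\frac1{10})$ and equal to $1$ near $o$. Put $f_\mu=\chi_0\,\mu^nF(\mu\,\cdot)$. For every $\delta\ge0$ and $0<\varepsilon<\frac14$, and all large $k$,*
$$
\left|\left\{B_*^\delta f_\mu\ge\mu^{\frac n2-\delta-2\varepsilon}\right\}\cap M_1\right|\ge c .
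$$

To prove this, we follow the spectral band of $f_\mu$ at each frequency
$$
t=r\mu,\qquad 1\le r\le1+\eta .
$$

#### 3.2.1. The source estimate

Write the round measure on $\Sigma$ as $j\,dx\,dy\,du\,d\vartheta$. Fix a nonzero $a_0\in C_c^\infty(-4.05,-3.95)$, and set
$$
\Theta=j^{-1/2}e^{i(\kappa x+\kappa'y)}a_0(u)\in C^\infty(S^{n-1}).
$$
Fix $\zeta\in C_c^\infty(\frac14,4)$ equal to $1$ on $[\frac12,2]$, and define $F$ by $\widehat F(\lambda\omega)=\zeta(\lambda)\Theta(\omega)$. Finally, fix a nonzero $\varphi\in C_c^\infty(0.4,0.6)$, and let $\widehat\varphi(\lambda)=\int\varphi(s)e^{-is\lambda}ds$.

We claim that, for a constant $c_n\ne0$,
$$
\zeta(P/t)\,\widehat\varphi(P-t)f_\mu=c_nt^{\frac{n-1}2}\big(V_t+O_{L^2}(t^{-1})\big),\qquad V_t=e^{itz}z^{-\frac{n-1}2}\varphi(z)\Theta(\omega). \tag{10}
$$

Up to an error of operator norm $O(t^{-\infty})$, the multiplier on the left equals
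$$
\widehat\varphi(P-t)+\widehat\varphi(-P-t)=2\int\varphi(s)e^{ist}\cos(sP)\,ds .
$$
By finite propagation speed, this operator acts on $f_\mu$ as it does in $\mathbb R^n$, and the result is supported in $\{z\le0.7\}$. Removing $\chi_0$ and the term $\widehat\varphi(-P-t)$ costs $O(t^{-\infty})$. We are left with
$$
(2\pi)^{-n}\int_0^\infty\widehat\varphi(\lambda-t)\,\zeta(\lambda/\mu)\,\lambda^{n-1}\int_{S^{n-1}}e^{i\lambda z\omega\cdot\omega'}\Theta(\omega')\,d\omega'\,d\lambda .
$$
For $z\le0.3$ this is $O(t^{-\infty})$, as one sees by inserting the definition of $\widehat\varphi$ and integrating by parts in $\lambda$. For $0.3\le z\le0.7$, stationary phase evaluates the inner integral as
$$
\sum_\pm c_\pm(\lambda z)^{-\frac{n-1}2}e^{\pm i\lambda z}\Theta(\pm\omega)+O(\lambda^{-\frac{n+1}2}).
$$
Integration in $\lambda$ then produces the factors $e^{\pm itz}\varphi(\pm z)$, and $\varphi(-z)=0$. This proves (10).

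Next apply Lemma 2 with $S=z$ for time $2$. The definition of $\Theta$ compensates for the change of cross-sectional measure, and we obtain
$$
U_t(2)V_t=e^{itz}e^{i(\kappa x+\kappa'y)}\varphi(z-2)\,a_0(w-z)+O_{L^2}(t^{-1}). \tag{11}
$$
The main term is supported where $2.4<z<2.6$ and $-1.7<w<-1.3$.

#### 3.2.2. The ascent estimate

Put $\varrho=t/\kappa=re^{kL}$. By (2), $tS_\varrho=\kappa x+tz+O(t^{-1})$ for bounded $z$. Up to $O_{L^2}(t^{-1})$, the right side of (11) is therefore the initial value of a beam $W_1(s)$ with phase $S_\varrho$ and amplitude $e^{i\kappa'y}\varphi(z-2)a_0(w-z)$. We consider this beam on the cover where $N$ is replaced by $\mathbb T^2\times\mathbb R_z$.

Define $\alpha$ by $\sin\alpha=e^z/\varrho$, and use the coordinates
$$
\tau=\log\tan\frac\alpha2,\qquad v=w-\alpha
$$
in place of $(z,w)$. For $\tau\le-1$, this change of variables and its inverse have bounded derivatives, uniformly in $t$. Moreover $dz\,dw=\cos\alpha\,d\tau\,dv$. By (1) and (8), the flow satisfies
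$$
\dot\tau=1,\qquad\dot v=b(v+\alpha)\cos\alpha,\qquad \alpha=2\arctan e^\tau . \tag{12}
$$
This planar system does not depend on $t$. Since the full flow commutes with translations in $x$ and $y$, the amplitude has the form
$$
A_s=e^{i\kappa'y}(\cos\alpha)^{-1/2}q_s(\tau,v),
$$
where $q_s$ is transported by (12) as in Definition 1. In particular $\|q_s\|_{L^2(d\tau\,dv)}\sim1$.

Initially $\tau=z-\log(2\varrho)+o(1)$. Put $T_1=kL-\frac92+\log2$. At time $T_1$ the support lies in $-2.2<\tau<-1.8$, so $\alpha<\frac13$ throughout $0\le s\le T_1$.

Along (12), $v$ is nondecreasing. It stays negative, because $v=0$ is a solution. Hence $-1.7<w<\frac13$, and the beam meets neither the source region nor the lens.

On any bounded time interval, $\alpha\to0$ uniformly as $k\to\infty$. There $v$ approaches a solution of $\dot v=b(v)$, and such solutions tend to $0$. By monotonicity, for each $\varepsilon_1>0$ there is $s_0$, independent of $k$, such that for large $k$
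$$
-\varepsilon_1\le v<0\qquad\text{for } s_0\le s\le T_1. \tag{13}
$$

The first derivatives of the vector field (12) are $O(e^\tau+|b'(v+\alpha)|)$. Since $b'=0$ on $[0,\infty)$, (13) shows that their integral along each trajectory is $o(k)$. The higher derivatives of the field are bounded. Apply Gronwall's inequality successively to the first three variational equations. It follows that the flow and its inverse have derivatives of order at most three bounded by $e^{o(k)}$. Thus
$$
\|q_s\|_{C^2}\le\mu^{o(1)},\qquad 0\le s\le T_1. \tag{14}
$$

By (7), $\|\Delta A_s\|_2\le\mu^{o(1)}$. The support of $A_s$ projects injectively to $M$, because its extent in $z$ is less than $L$. Lemma 2 and (11) now give
$$
U_t(2+T_1)V_t=W_1(T_1)+o_{L^2}(1). \tag{15}
$$

We record two further properties of $q:=q_{T_1}$. First, by (13), $v=o(1)$ on its support. Second, there is a function $Q$, depending on $k$ but not on $r$, such that
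$$
\int|q(\tau,v)|^2d\tau\le Q(v),\qquad\int Q(v)\,dv\lesssim1. \tag{16}
$$
Indeed, as $r$ varies, all the densities $|q_0|^2$ are bounded by a constant times the indicator of a single rectangle of bounded area. Push this majorant forward by (12) and integrate in $\tau$.

#### 3.2.3. The descent estimate

We recenter the coordinates by the isometry $\gamma^{-k}$. Up to an additive constant, the phase of $W_1(T_1)$ becomes $S_r$. The factor $e^{i\kappa'y}$ becomes $e^{i\kappa''y}$, with $\kappa''=e^{-kL}\kappa'$.

Let $\Omega$ be the set of $(\tau,\rho,y,v,\vartheta)$ with $\tau>-3$ and $|\rho-\frac12|,|y|,|v|<\eta$. Map it to $\mathbb R^3\times\mathbb R\times\mathbb T^{n-4}$ by
$$
(x,z)=c_{r,\rho}(\tau),\qquad w=v+\int_{c_{r,\rho}((-\infty,\tau])}e^{-z}dx . \tag{17}
$$
By Lemma 3(ii), this is a local diffeomorphism. Before the lens, $\tau$ and $v$ agree with the previous coordinates. On the image $0<w<4$, so $b=0$ there.

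The metric of $M$, pulled back to $\Omega$, is (6) with $G$ in place of $G_0$. To see this, note that for $-3<\tau\le0$ the point (17) lies within $O(\sqrt\eta)$ of the corresponding point of the unperturbed curve with $r=1$, $\rho=\frac12$, $y=v=0$. On that curve $w=\alpha$. There are two consequences.

- Wherever $G\ne G_0$ along (17), we have $\Xi=1$, by Lemma 3(i).
- Whenever $|w-\frac\pi4|<2\eta_0$, the point $(x,y,z)$ lies in $B(p_0,10\eta_0)$. It therefore avoids all other $\Gamma$-translates of the lens.

For $\tau\ge0$ we have $w>1$, and no lens is present.

Extend $S_r$ to $\Omega$ by arc length along the geodesics $c_{r,\rho}$. By the Gauss lemma, the extension has unit gradient. By (8), its gradient flow is translation in $\tau$.

Fix a nonzero smooth function $\psi_1(\rho,y)\ge0$, compactly supported in $|\rho-\frac12|,|y|<\eta$. Let $W_2(s)$ be the beam on $\Omega$ whose initial amplitude is $\psi_1$ times that of $W_1(T_1)$.

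Write the volume form as $\mathcal J\,d\tau\,d\rho\,dy\,dv\,d\vartheta$. Before the lens, $\mathcal J=\frac r2\rho^{-3/2}\cos\alpha$. Hence the amplitude of $W_2$ is
$$
A_s=\mathcal J^{-1/2}\,\psi_2(\rho,y)\,q(\tau-s,v),\qquad\psi_2=\left(\tfrac r2\rho^{-3/2}\right)^{1/2}e^{i\kappa''y}\psi_1. \tag{18}
$$
Unfolding the sum over preimages gives
$$
\langle W_1(T_1),W_2(0)\rangle=|\mathbb T^{n-4}|\,\|q\|_2^2\iint\tfrac r2\rho^{-3/2}\psi_1\,d\rho\,dy\ge c_0>0. \tag{19}
$$

We now describe this beam after the lens, where $\tau\ge0$. Set
$$
\xi=(x-x_r)e^{-z},\qquad\ell=-z-\log(1+\xi^2),\qquad a=-\xi e^{\ell}.
$$
Then $a+ie^\ell=-1/(x+ie^z-x_r)$. This hyperbolic isometry sends $x_r$ to infinity, so the geodesics ending at $x_r$ become the lines $a=\text{const}$, with arc length $\ell$. Their angle with the vertical in the original coordinates is $\pi+2\arctan\xi$. By Lemma 3 and dilation invariance,
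$$
ra=a_1(\rho),\qquad\ell=\tau+\ell_1(\rho)-\log r,\qquad w=v+D(\rho)+\pi+2\arctan\xi, \tag{20}
$$
where $a_1$ and $\ell_1$ are smooth and $a_1'\ne0$.

Since $e^{-z}dx\,dz=e^{-\ell}da\,d\ell$, we obtain
$$
\mathcal J=\frac{e^{-2\ell}\,|a_1'(\rho)|}{r(1+\xi^2)}.
$$
Consequently, for $s\ge3$, the support of $A_s$ has volume $O(e^{-2s})$, and on it
$$
\mathcal J\sim e^{-2s},\qquad z=-s+O(1),\qquad|\xi|\lesssim e^{-s},\qquad|x-x_r|\lesssim e^{-2s}. \tag{21}
$$

In the variables $(\xi,y,z,w)$, the vector fields appearing in (7) are
$$
\partial_z-\xi\partial_\xi,\qquad\partial_\xi+\partial_w,\qquad e^{-z}\partial_y,\qquad\partial_w .
$$
Also $a=-\xi e^{-z}/(1+\xi^2)$. By (18) and (20), each of these fields costs at most a factor $O(e^s)$ when applied to $A_s$, apart from the derivatives of $q$. Using (14), we get $|\Delta A_s|\le\mu^{o(1)}e^{3s}$, and therefore
$$
\|\Delta A_s\|_2\le\mu^{o(1)}e^{2s}.
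$$
For $0\le s\le3$, the same bound follows directly from (14) and (18).

The projection to $M$ has bounded multiplicity on the support of $A_s$. For $s\le3$ this follows from compactness, and for $s\ge3$ from (5), (20) and (21).

Now fix
$$
T=\left(\tfrac12-\varepsilon\right)\log\mu .
$$
For $T\le s\le T+1$, Lemma 2 and the Cauchy–Schwarz inequality yield
$$
\|W_2(s)-U_t(s)W_2(0)\|_2\le\mu^{-2\varepsilon+o(1)},\qquad\|W_2(s)\|_1\lesssim e^{-T}. \tag{22}
$$
Moreover, $W_2(s)$ is supported in $M_1$, by (20).

#### 3.2.4. The averaging estimate

The separation of the frequencies is expressed by the pointwise bound
$$
\int_1^{1+\eta}\!\!\int_T^{T+1}|W_2(s)|^2\,ds\,dr\lesssim1\qquad\text{on }M. \tag{23}
$$

By (21), all the supports involved lie over a set of the form (5). It therefore suffices to prove (23) for $A_s$, at a fixed point $(x,y,z,w)$ of the cover with $z=-T+O(1)$.

Only those $r$ with $|x-x_r|\lesssim e^{-2T}$ contribute. On that interval,
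$$
\xi=O(e^{-T}),\qquad\partial_r\xi=O(e^T),\qquad\partial_r(ra)\sim e^{2T}.
$$
By (20), the $r$ for which $|\rho-\frac12|<\eta$ form a subinterval, on which $|\partial_r\rho|\sim e^{2T}$. Since $D'\ge\frac14$, the last identity in (20) shows that $v=v(r)$ is monotone there, with $|\partial_rv|\sim e^{2T}$. Integrate (18) first in $s$ and use (16). This gives
$$
\iint|A_s|^2\,ds\,dr\lesssim e^{2T}\int Q(v(r))\,dr\lesssim\int Q(v)\,dv\lesssim1,
$$
which proves (23).

#### 3.2.5. Combining the estimates

For $1\le r\le1+\eta$ and $T\le s\le T+1$, define
$$
h_{r,s}=c_n^{-1}t^{-\frac{n-1}2}\,U_t(2+T_1+s)\,\zeta(P/t)\,\widehat\varphi(P-t)f_\mu .
$$
By (10), $\|h_{r,s}\|_2\lesssim1$. By (10), (15), (19), (22) and unitarity,
$$
|\langle h_{r,s},W_2(s)\rangle|=|\langle W_1(T_1),W_2(0)\rangle|+o(1)\ge\frac{c_0}2 .
$$

Let $X$ be the set of points of $M_1$ at which $\sup_{r,s}|h_{r,s}|>c_1e^T$. Split the inner product over $X$ and $M_1\setminus X$. By (22),
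$$
\frac{c_0}2\le Cc_1+C\left(\int_X|W_2(s)|^2\right)^{1/2}.
$$
Choose $c_1=c_0/(4C)$, rearrange, square, and integrate in $r$ and $s$. By (23), we conclude that $|X|\ge c$ for a fixed $c>0$.

As functions of $(\lambda^2-t^2)/2t$, the multipliers $\zeta(\lambda/t)\widehat\varphi(\lambda-t)$ form a bounded subset of $\mathcal S(\mathbb R)$. Since $2+T_1+s\lesssim\log\mu$, Lemma 1 gives
$$
|h_{r,s}|\lesssim(\log\mu)^C\mu^{\delta-\frac{n-1}2}B_*^\delta f_\mu .
$$
Hence $B_*^\delta f_\mu\gtrsim(\log\mu)^{-C}\mu^{\frac n2-\delta-\varepsilon}$ on $X$. This proves Proposition 1. ∎

### 3.3. Divergence as a consequence of the lower bound

We use Banach's continuity principle [Gar70]. If a countable family of linear maps from a Banach space to the measurable functions on a finite measure space is continuous in measure, and its maximal function is finite almost everywhere for every input, then the maximal operator is continuous in measure at $0$. It applies to $B_*^\delta$, since the supremum may be taken over rational $R$.

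*Proof of Theorem 1.* Choose $0<\varepsilon<\frac14$ with $\delta+3\varepsilon<n\left(\frac1p-\frac12\right)$. Since $\|f_\mu\|_p\lesssim\mu^{n-n/p}$, the functions
$$
\tilde f_\mu=\mu^{-\frac n2+\delta+2\varepsilon}f_\mu
$$
tend to $0$ in $L^p(M)$. By Proposition 1, however, $B_*^\delta\tilde f_\mu\ge1$ on a set of measure at least $c$.

The continuity principle therefore gives $f\in L^p(M)$ with $B_*^\delta f=\infty$ on a set of positive measure. For $R$ in a bounded range, $B_R^\delta f$ is a bounded combination of finitely many eigenfunctions. So $\limsup_{R\to\infty}|B_R^\delta f|=\infty$ on that set. ∎

### 3.4. Sharpness of the index

We now check that no manifold requires a larger order. Together with Theorem 1, this proves Corollary 1.

**Proposition 2.** *Let $M$ be any closed connected $n$-manifold, $1\le p\le2$, and $\delta>n\left(\frac1p-\frac12\right)$. Then $B_R^\delta f\to f$ almost everywhere for every $f\in L^p(M)$.*

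*Proof.* We use the multiplier theorem in the following form [DOS02, Theorem 3.1]. If $\sigma>\frac n2$ and $m(0)=0$, then the weak type $(1,1)$ norm of $m(P)$ is $\lesssim\sup_{R>0}\|\zeta\,m(R\,\cdot)\|_{C^\sigma}$.

Let $f$ be smooth, and assume without loss of generality that it has mean zero. Put
$$
m(u)=(1-e^{2u})_+^\delta-\exp(-e^{2u}).
$$
Then $B_R^\delta f=e^{\Delta/R^2}f+m(\log P-\log R)f$. The maximal operator of the first term is of weak type $(1,1)$.

The Fourier transform $\widehat m$ is a symbol of order $-1-\delta$. So $m=\sum_{j\ge0}m_j$, where $\widehat m_j$ is supported in $[-2^j,2^j]$ and
$$
|m_j^{(i)}(u)|\lesssim_i 2^{j(i-\delta)}(1+2^j|u|)^{-2}.
$$
The sampling theorem gives
$$
\sup_u|m_j(\log P-u)f|\le\Big(\sum_{l\in\mathbb Z}|m_j(\log P-2^{-j}l)f|^2\Big)^{1/2}.
$$
For any choice of signs, the operator $\sum_l\pm m_j(\log P-2^{-j}l)$ has $L^2$ norm $O(2^{-j\delta})$ and weak type $(1,1)$ norm $O(2^{j(\sigma-\delta)})$. By interpolation, the finiteness of $|M|$, and Khintchine's inequality,
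$$
\Big\|\sup_u|m_j(\log P-u)f|\Big\|_{L^{1/2}}\lesssim2^{j\left(\sigma(\frac2p-1)-\delta\right)}\|f\|_p .
$$

For $\sigma$ close to $\frac n2$ the exponent is negative. Summing the square roots in $j$ gives $\|B_*^\delta f\|_{L^{1/2}}\lesssim\|f\|_p$. This extends to all $f\in L^p$ by Fatou's lemma. Since convergence holds for smooth functions, the proposition follows. ∎

## 4. Further consequences: localization and Sobolev data

In Proposition 1 the source and the set of large values are far apart. Thus localization fails in the same range of orders. The argument also shows how much smoothness of the data is needed to compensate for a low order.

**Corollary 2.** *Let $M$ be the manifold of Theorem 1. Let $1\le p<2$ and $\delta,\sigma\ge0$ satisfy*
$$
\delta+\sigma<n\left(\frac1p-\frac12\right).
$$
*Every sufficiently small closed ball centered at $o$ supports a function $f$ in the Bessel potential space $W^{\sigma,p}$ with the following property. The means $B_R^\delta f$ are unbounded on a subset of $M_1$ of positive measure, although $f$ vanishes near $M_1$.*

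*Proof.* Choose $\chi_0$ supported in the given ball. In the Euclidean chart, $\|f_\mu\|_{W^{\sigma,p}}\lesssim\mu^{\sigma+n-n/p}$. Repeat the argument of Section 3.3 on the Banach space of $W^{\sigma,p}$ functions supported in the ball, with the means restricted to $M_1$. ∎

**Remark 1.** For the partial sums themselves, that is, for $\delta=0$, Corollary 2 is sharp up to the endpoint. If $\sigma>n\left(\frac1p-\frac12\right)$, then $W^{\sigma,p}$ embeds in $W^{\varepsilon,2}$ for some $\varepsilon>0$. Weyl's law and the Rademacher–Menshov theorem then give almost everywhere convergence on every closed manifold. So for $n\ge4$ and $p<2$, the universal regularity threshold for almost everywhere convergence of eigenfunction expansions is that of the Sobolev embedding into $L^2$.
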